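\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, geometry}
\usepackage[colorlinks=true]{hyperref}

\title{Fano hypersurfaces with linearly growing degrees of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Oc{{\mathcal O}}
\def\Qpbar{{\overline{\mathbb Q}_p}}
\def\Fpbar{{\overline{\mathbb F}_p}}
\def\Ebar{{\overline{E}}}
\def\irr{{\mathrm{irr}}}
\def\rul{{\mathrm{irr}_{\mathrm{rul}}}}

\begin{document}
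\maketitle

\section*{Introduction}

Smooth hypersurfaces of low degree are covered by rational curves, yet most of them are not rational. A variety is called \textit{ruled} when it is birational to a product $Z\times \P^1$. Koll\'ar \cite{Kollar95} showed that a very general complex hypersurface $X\subset\P^{n+1}$ of dimension $n\ge 3$ and degree $d\ge 2\lceil (n+3)/3\rceil$ is not ruled, and Fiammengo \cite{Fiammengo} recently lowered this threshold to $2\lceil (n+2)/3\rceil$. More is known about stable rationality. Following work of Totaro \cite{Totaro16} and Schreieder \cite{Schreieder}, it has been excluded for very general $X$ of any dimension, by Hotchkiss \cite{Hotchkiss} when $d\ge 5$ and by B\"ohning, von Bothmer, Pirutka, and Zhang \cite{BBPZ} when $d=4$.

The failure of rationality and of ruledness can be quantified. The \textit{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow \P^n$. It is bounded below by
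\[
\rul(X):=\min\{\deg\varphi \mid \varphi\colon X\dashrightarrow Z\times\P^1 \text{ dominant and generically finite}\}.
\]
Chen and Stapleton \cite{CS} proved that for very general hypersurfaces of fixed \textit{codegree} $e:=n+2-d$, both invariants are eventually at least $\sqrt n/4$. Their argument, like its sharpening in \cite{Fiammengo}, takes traces of the differential forms that Koll\'ar found on a resolution of an inseparable cyclic cover. In the Fano range, both papers give bounds of order at most $\sqrt n$. We give a short and elementary proof of the theorem of Chen and Stapleton, which turns out to yield a linear bound.

\begin{Lthm}\label{Linear}
A very general complex hypersurface $X\subset\P^{n+1}$ of dimension $n\ge 15$ and degree $d\ge 10$ satisfies
\[
\irr(X)\ge\rul(X)>\min\left\{\frac{n+1}{8},\ \frac{d+2}{6}\right\}.
\]
\end{Lthm}

\noindent This contains \cite[Thm.~A]{CS}, including its form for ruled targets and its explicit range:

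\begin{Lcor}[Chen--Stapleton]\label{SquareRoot}
If $X$ is a very general complex hypersurface of dimension $n$ and codegree $e\le 1+\frac14\sqrt{n+2}$, then
\[
\irr(X)\ge \rul(X)\ge \tfrac14\sqrt{n+2}.
\]
In particular, for each fixed $e$ one has $\irr(X)\ge\frac14\sqrt n$ whenever $n>(4e-4)^2-2$.
\end{Lcor}

The proof uses hypersurfaces that are $p$-adically close to one with affine equation
\[
a_1q_1^p+\dots+a_cq_c^p=p^px_0.
\]
Here the $q_i$ are quadrics cutting out a product of curves $C_0\times\dots\times C_r$ of gonality at least $p$, the function $x_j$ is a coordinate on $C_j$, and the $a_i$ are monomials in $x_1,\dots,x_r$. Setting $w_i=q_i/p$ and reducing modulo $p$, we get the hypersurface
\[
a_1w_1^p+\dots+a_cw_c^p=x_0\qquad\text{in }\ C_0\times\dots\times C_r\times \A^c.
\]
Suppose that it has a map of degree less than $p$ to $Z\times\P^1$. The gonality bound forces the $x_j$ to be algebraic over the function field of $Z$. Linear algebra over the field of $p$-th powers then forces the same for the $w_i$, which is absurd. The precise outcome is as follows.

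\begin{Lthm}\label{Prime}
Let $p$ be a prime and let $r\ge 1$ be an integer with $(r+1)(p+1)\le n+1$. Suppose that there are $n-r$ distinct monomials in $r$ variables, each having degree at most $d-2p$ and all exponents less than $p$. Then a very general complex hypersurface $X\subset\P^{n+1}$ of degree $d$ has $\rul(X)\ge p$.
\end{Lthm}

\noindent The whole argument takes place at one generic point of the special fiber. It therefore needs no analysis or resolution of singularities and no trace map on forms. A single degeneration handles all degrees, divisible by $p$ or not. Besides basic field theory, we use only Bertini's theorem, adjunction and Riemann--Roch for curves, and Krull's height theorem.

Several of the ideas are borrowed. Reducing modulo $p$ to obstruct ruledness is Koll\'ar's method, and the substitution $w_i=q_i/p$ is a version, for several equations at once, of the degeneration of Mori \cite{Mori} used in \cite{Kollar95}. From \cite{CS} we take the plan of specializing $\rul$ and of using that maps of degree less than $p$ are separable. Our proof of the specialization step is a form of Ohm's proof of the ruled residue theorem \cite{Ohm}. The linear algebra step is the mechanism behind Totaro's theorem that anisotropic quasilinear quadrics of first Witt index one are not separably uniruled \cite[\S3]{Totaro08}; quasilinear hypersurfaces of degree $p$ were studied by Scully \cite{Scully}. Degenerations to quadric bundles over projective space are central to \cite{Schreieder, Hotchkiss}. What we add is the choice of a product of curves as the base. Each new factor raises the dimension without raising the degree of the $q_i$, and this has a further consequence.

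\begin{Lcor}\label{Bounded}
Let $p$ be a prime. If $d\ge 2p+2$ and $n+1\ge 2(p+1)^2$, then a very general complex hypersurface $X\subset\P^{n+1}$ of degree $d$ has $\rul(X)\ge p$. In particular, $X$ is not ruled if $d\ge 6$ and $n\ge 17$.
\end{Lcor}

The specialization step occupies \S1, and the four results above are proved in \S2. A polynomial of degree $d$ is called \textit{generic} if the coefficients of all the monomials of degree at most $d$ are algebraically independent over $\Q$. Over $\C$ this holds outside countably many proper closed subsets, and we prove our results for every hypersurface with a generic affine equation. For a field $K$ of characteristic $p$, we write $K^p$ for the subfield of $p$-th powers.

\section{Ruled subfields survive reduction}

In this section we show that $\rul$ does not increase on passing to a residue field of the same transcendence degree. This is the field-theoretic form of \cite[Thm.~B]{CS}, which was deduced there from results of Abhyankar, Zariski, and Matsusaka. We prove it directly, following \cite{Ohm}.

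\begin{definition}
For a finitely generated field extension $K/k$ of positive transcendence degree, let $\rul(K/k)$ be the minimum of $[K:E(t)]$, where $E$ runs over the intermediate fields and $t\in K$ over the elements transcendental over $E$. For a $k$-variety $X$ we have $\rul(X)=\rul(k(X)/k)$.
\end{definition}

Given a valuation $v$ on a field $L$, we write $\kappa(M)$ for the residue field of a subfield $M\subset L$. A \textit{unit} is an element of value $0$.

\begin{lem}\label{Specialize}
Let $F\subset L$ be fields and let $v$ be a valuation on $L$. If $L/F$ and $\kappa(L)/\kappa(F)$ are finitely generated of the same transcendence degree $n\ge1$, then
\[
\rul\bigl(\kappa(L)/\kappa(F)\bigr)\le\rul(L/F).
\]
\end{lem}

\begin{proof}
Choose $F\subset E\subset E(t)\subset L$ attaining the minimum on the right. Dividing a relation by a coefficient of least value shows that linear or algebraic dependence passes to residues. Hence
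\[
[\kappa(L):\kappa(E(t))]\le [L:E(t)]\qquad\text{and}\qquad \operatorname{trdeg}\bigl(\kappa(E)/\kappa(F)\bigr)\le n-1.
\]
Let $E'$ be the algebraic closure of $\kappa(E)$ in $\kappa(E(t))$. These inequalities show that $E'\neq\kappa(E(t))$, and that it is enough to generate $\kappa(E(t))$ over $E'$ by one element.

Among the units $u\in E(t)$ whose residue $\tilde u$ is not in $E'$, choose one for which $m=[E(t):E(u)]$ is least. Note that $\tilde u$ is transcendental over $E'$. Let $P\subset E[t]$ be the space of polynomials of degree less than $m$. A quotient $g/h$ of nonzero elements of $P$ either lies in $E$ or satisfies $[E(t):E(g/h)]<m$. So if $v(g/h)\ge0$, then the residue of $g/h$ lies in $E'$.

Since $1,t,\dots,t^{m-1}$ is a basis of $E(t)$ over $E(u)$, every nonzero element of $E(t)$ is a quotient of two nonzero sums $\sum g_iu^i$ with $g_i\in P$. If $g$ is a coefficient of least value in such a sum, then
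\[
\sum g_iu^i=g\,\varepsilon,\qquad\text{where }\ \varepsilon=\sum (g_i/g)u^i
\]
is a unit whose residue is a nonzero element of $E'[\tilde u]$. Thus every unit of $E(t)$ has the form $(g/h)(\varepsilon/\varepsilon')$, with $g,h\in P$ and $\varepsilon,\varepsilon'$ as above. Then $g/h$ is also a unit, so its residue is in $E'$. We conclude that $\kappa(E(t))=E'(\tilde u)$.
\end{proof}

\section{Irrationality of very general hypersurfaces}

In this section we prove Theorem~\ref{Prime} and deduce the other results from it. We begin with two classical facts. The first is the gonality bound that comes from positivity of the canonical bundle (compare \cite[\S1]{BDELU}). The second is the easy half of Mac Lane's criterion for separability (see \cite[\S26]{Matsumura}).

\begin{lem}\label{Gonality}
Let $k$ be a field of characteristic $p$, and let $C\subset\P^m_k$ be a smooth complete intersection of $m-1$ quadrics, where $m\ge p+1$. Let $k\subset E\subset E(t)\subset K$ be fields such that $t$ is transcendental over $E$, the field $E$ is algebraically closed in $K$, and $[K:E(t)]<p$. Then $C(K)=C(E)$.
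\end{lem}

\begin{proof}
Let $\Ebar$ be the algebraic closure of $E$ in an algebraic closure of $K$. The compositum $K\Ebar$ is the function field of a smooth projective curve $\Gamma$ over $\Ebar$, and $t\colon\Gamma\to\P^1$ has degree less than $p$. A $K$-point of $C$ gives a morphism $f\colon\Gamma\to C_{\Ebar}$. As $K\cap\Ebar=E$, it suffices to show that $f$ is constant.

Suppose not. The divisors $f_*t^*(a)$, for $a\in\P^1(\Ebar)$, are effective, linearly equivalent, and of degree less than $p$. They are not all equal, because their supports cover $C_{\Ebar}$. So $C_{\Ebar}$ has a nonconstant rational function of degree less than $p$. This function is separable, so its general fiber $D$ is reduced, and $h^0(D)\ge2$.

By adjunction $\omega_C=\Oc_C(m-3)$, and $m-3\ge p-2\ge\deg D-1$. For each point of $D$ there is therefore a product of $m-3$ linear forms vanishing at the other points of $D$ but not at that one. Hence $D$ imposes independent conditions on $H^0(\omega_{C_{\Ebar}})$. Riemann--Roch now gives $h^0(D)=1$, a contradiction.
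\end{proof}

\begin{lem}\label{MacLane}
Let $E$ be a field of characteristic $p$, and let $K$ be a finite separable extension of a rational function field $E(t_1,\dots,t_s)$. If $b_1,\dots,b_\ell\in E$ are linearly independent over $E^p$, then they are linearly independent over $K^p$.
\end{lem}

\begin{proof}
By induction we may assume that $K=E(\theta)$, with $\theta$ transcendental or separable algebraic. Suppose that $\sum b_iy_i^p=0$ with $y_i\in K$. After clearing denominators in the transcendental case, write $y_i=\sum_j e_{ij}\theta^j$ with $e_{ij}\in E$ and $0\le j<[K:E]\le\infty$. Then
\[
\sum_j\Bigl(\sum_i b_ie_{ij}^p\Bigr)\theta^{pj}=0.
\]
These powers $\theta^{pj}$ are linearly independent over $E$; in the algebraic case this is because $E(\theta^p)=E(\theta)$. So each inner sum vanishes, and all the $e_{ij}$ are zero.
\end{proof}

\begin{construction}\label{Fiber}
Let $p,r,n,d$ be as in Theorem~\ref{Prime}, and put $c=n-r$. Write $n+1=m_0+\dots+m_r$ with every $m_j\ge p+1$. By Bertini's theorem, there is a smooth complete intersection $C_j\subset\P^{m_j}$ of $m_j-1$ quadrics over $\Fpbar$. Choose a standard affine chart $\A^{m_j}$ meeting $C_j$, and a coordinate $x_j$ of this chart whose differential is not identically zero on $C_j$. The product of the affine curves
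\[
B=\prod_{j=0}^r\,(C_j\cap\A^{m_j})\subset\A^{n+1}
\]
is cut out by $\sum(m_j-1)=c$ polynomials $q_1,\dots,q_c$ of degree at most $2$. We write $z$ for the full list of $n+1$ coordinates, which includes $x_0,\dots,x_r$. Let $a_1,\dots,a_c$ be distinct monomials in $x_1,\dots,x_r$, of degree at most $d-2p$ and with all exponents less than $p$.

Now let $k\subset\Fpbar$ be any subfield containing the coefficients of the $q_i$. Using coordinates $w_1,\dots,w_c$ on $\A^c$, define the $k$-scheme
\[
W=\Bigl\{x_0=\sum_{i=1}^c a_iw_i^p\Bigr\}\subset B\times\A^c.
\]
The map $(x_0,\dots,x_r)\colon B\to\A^{r+1}$ is a product of separable maps of curves, so it is finite, \'etale, and surjective over a dense open set. Its base change along the dominant map
\[
\A^n\to\A^{r+1},\qquad (x_1,\dots,x_r,w_1,\dots,w_c)\mapsto\Bigl(\sum a_iw_i^p,\ x_1,\dots,x_r\Bigr),
\]
is the projection $W\to\A^n$. We may therefore choose a point $\xi\in W$ over the generic point of $\A^n$. Its local ring $K:=\Oc_{W,\xi}$ is a field, finite and separable over the rational function field $k(x_1,\dots,x_r,w_1,\dots,w_c)$.
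\end{construction}

\begin{prop}\label{Obstruction}
The field $K$ of Construction~\ref{Fiber} satisfies $\rul(K/k)\ge p$.
\end{prop}

\begin{proof}
Suppose that $k\subset E\subset E(t)\subset K$, with $t$ transcendental over $E$ and $[K:E(t)]<p$. We may replace $E$ by its algebraic closure in $K$. The projection $W\to C_j$ gives a $K$-point of $C_j$, so Lemma~\ref{Gonality} shows that $x_0,\dots,x_r\in E$. In particular, $a_1,\dots,a_c\in E$.

The $a_i$ are distinct monomials with exponents less than $p$, so they are linearly independent over $k(x_1,\dots,x_r)^p$. By Lemma~\ref{MacLane}, applied to $K/k(x_1,\dots,x_r)$, they are linearly independent over $K^p$.

The extension $K/E(t)$ is separable because its degree is less than $p$, so Lemma~\ref{MacLane} also applies to $K/E$. The relation $x_0=\sum a_iw_i^p$ makes $x_0,a_1,\dots,a_c$ linearly dependent over $K^p$, and hence over $E^p$. As the $a_i$ are independent, we get $x_0=\sum a_ie_i^p$ for some $e_i\in E$. Subtracting the two relations gives
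\[
\sum a_i(w_i-e_i)^p=0,
\]
so $w_i=e_i\in E$ for all $i$. Thus $E$ contains $k(x_1,\dots,x_r,w_1,\dots,w_c)$, and $K$ is algebraic over $E$. This contradicts the transcendence of $t$.
\end{proof}

It remains to realize $K$ as a residue field of a generic hypersurface.

\begin{proof}[Proof of Theorem~\ref{Prime}]
Lift the $q_i$ to polynomials of degree at most $2$ over the ring of integers of $\Qpbar$, keeping the same names. Since $\Z_p$ is uncountable, there is a polynomial $H\in\Z_p[z]$ of degree $d$ whose coefficients, one for each monomial of degree at most $d$, are algebraically independent over the field generated by the coefficients of the $q_i$. As $\deg(a_iq_i^p)\le d$, the polynomial
\[
G=\sum_{i=1}^c a_iq_i^p-p^px_0+p^{p+1}H
\]
is generic of degree $d$. The fields $\C$ and $\Qpbar$ are algebraically closed and have the same transcendence degree over $\Q$. So any generic complex polynomial of degree $d$ in $z$ is carried to $G$ by some field isomorphism $\C\cong\Qpbar$. It therefore suffices to show that $\rul(X)\ge p$ for the smooth hypersurface $X\subset\P^{n+1}_{\Qpbar}$ with affine equation $G=0$.

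Choose a finite extension $F/\Q_p$ over which the $q_i$ and a map $X\dashrightarrow Z\times\P^1$ of least degree are defined. If $L$ is the fraction field of $F[z]/(G)$, then $\rul(L/F)\le\rul(X)$. Let $R\subset F$ be the ring of integers, with uniformizer $\pi$ and residue field $k$, and set
\[
S=R[z,w_1,\dots,w_c]\Big/\Bigl(q_1-pw_1,\ \dots,\ q_c-pw_c,\ \ \sum a_iw_i^p-x_0+pH\Bigr).
\]
Eliminating $w_i=q_i/p$ gives $S[1/p]=F[z]/(G)$, while $S/\pi S$ is the coordinate ring of $W$.

Let $\xi\in W$ and $K$ be as in Construction~\ref{Fiber}. Since $S_\xi/\pi S_\xi=K$ is a field, the maximal ideal of the Noetherian local ring $S_\xi$ is generated by $\pi$. The closure of $\xi$ has dimension $n$, so $\xi$ has codimension $c+2$ in $\A^{n+1+c}_R$. As $S$ is defined by $c+1$ equations, Krull's theorem gives $\dim S_\xi\ge1$. Hence $S_\xi$ is a discrete valuation ring. Its fraction field $S_\xi[1/p]$ is a localization of $F[z]/(G)$, so it equals $L$.

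We have found a valuation on $L$ with $\kappa(L)=K$ and $\kappa(F)=k$. Both $L/F$ and $K/k$ have transcendence degree $n$, so Lemma~\ref{Specialize} and Proposition~\ref{Obstruction} give
\[
\rul(X)\ge\rul(L/F)\ge\rul(K/k)\ge p.\qedhere
\]
\end{proof}

The other results follow by counting monomials. Given $p$, we take $r=\lfloor (n+1)/(p+1)\rfloor-1$. Then $n+1\le(r+1)(p+1)+p$, that is,
\[
n-r\le(r+2)p.\tag{$\ast$}
\]

\begin{proof}[Proof of Theorem~\ref{Linear}]
Put $s=\min\{(n-3)/4,\ (d-1)/3\}$, so that $s\ge3$. Let $p$ be the largest prime with $p\le s$. Then $p\ge3$, $r\ge3$, and $d-2p\ge p+1$. The $(r+2)p$ monomials
\[
x_1^i\mu,\qquad 0\le i<p,\quad \mu\in\{1,\ x_2,\dots,x_r,\ x_2^2,\ x_3^2\},
\]
are distinct, have degree at most $p+1$, and have all exponents less than $p$. By $(\ast)$ and Theorem~\ref{Prime}, we get $\rul(X)\ge p$. Bertrand's postulate provides a prime $p'$ with $p<p'<2p$, and $p'>s$ by the choice of $p$. Therefore
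\[
2p\ge p'+1>s+1=\min\left\{\frac{n+1}{4},\ \frac{d+2}{3}\right\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{SquareRoot}]
For $n\le14$ the claimed bound is at most $1$. For $n\ge15$ we have $\frac14\sqrt{n+2}\le\frac18(n+1)$, so $d=n+2-e\ge\frac78(n+1)\ge14$. In particular $\frac16(d+2)>\frac18(n+1)$, and Theorem~\ref{Linear} gives
\[
\rul(X)>\tfrac18(n+1)\ge\tfrac14\sqrt{n+2}.
\]
Finally, $n>(4e-4)^2-2$ implies $e\le1+\frac14\sqrt{n+2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Bounded}]
Here $r\ge2p+1$ and $d-2p\ge2$. The number of squarefree monomials of degree at most $2$ in $r$ variables is
\[
1+\tfrac12r(r+1)>\tfrac12(r+2)(r-1)\ge(r+2)p,
\]
so Theorem~\ref{Prime} applies by $(\ast)$. The last assertion is the case $p=2$.
\end{proof}

\begin{remark}
Projection from a point of $X$ has degree $d-1$. So for very general Fano hypersurfaces with $n\ge15$ and $d\ge10$, Theorem~\ref{Linear} gives
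\[
d/8<\irr(X)\le d-1.
\]
This supplies the linear bound hoped for in the closing remark of \cite{CS}. We have not tried to optimize the constant.
\end{remark}

\end{document}
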